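\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\BC}{\mathbb{C}}\newcommand{\BN}{\mathbb{N}}\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\CC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}\newcommand{\CH}{\mathcal{H}}\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}\newcommand{\CN}{\mathcal{N}}\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}\newcommand{\CT}{\mathcal{T}}\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}\newcommand{\CX}{\mathcal{X}}\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\ba}{\mathbf{a}}\newcommand{\be}{\mathbf{e}}\newcommand{\bi}{\mathbf{i}}
\newcommand{\bk}{\mathbf{k}}\newcommand{\bl}{\mathbf{l}}\newcommand{\bn}{\mathbf{n}}
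\newcommand{\bs}{\mathbf{s}}
\newcommand{\bpi}{{\boldsymbol\pi}}\newcommand{\bth}{{\boldsymbol\theta}}
\newcommand{\bka}{{\boldsymbol\kappa}}\newcommand{\bep}{{\boldsymbol\epsilon}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\dens}{\mathrm{dens}}\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ov}{\overline}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Density one non-vanishing of balanced triple product $L$-values in the weight aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $M\geq 8$ and an even Dirichlet character of conductor $3^M$. Among the triples of newforms of weight $k$, level $2\cdot 3^M$ and this nebentypus with root number $+1$, we prove that the proportion whose central triple product $L$-value is non-zero tends to $1$ as $k\to\infty$. The same holds for three characters in general position when the weights range over all balanced triples. This establishes the even sign case of the minimalist conjecture for these families of $L$-functions of degree eight.

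The proof is $3$-adic. We order the newforms by slope and show that the trilinear periods obey recurrences with analytic coefficients. A positive density of zeros then forces triple product $3$-adic $L$-functions to vanish identically on many sheets of an eigencurve, which we rule out.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The subject of this paper is the central value of the triple product $L$-function of three holomorphic newforms of large weight. In the families we consider, the functional equation forces it to vanish for half of the triples, and it is expected to be non-zero for almost all of the others. We prove this expectation in the balanced range for newforms of level $2\cdot3^M$ with $M\geq 8$ and nebentypus of conductor $3^M$ (see Theorems~\ref{thm:A} and~\ref{thm:B}).

\subsection{Overview}
Consider a natural family of symplectic self-dual automorphic representations. The minimalist conjecture asserts that, outside a subset of density zero, their $L$-functions vanish at the centre to the least order allowed by the root number. It would follow from the Katz--Sarnak density conjecture (cf.~\cite{SST}). In particular, the central value should be non-zero for $100\%$ of the members with root number $+1$.

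The standard approach is by mollified moments. It gives the proportion one half for modular forms \cite{IS}, and a positive proportion for Rankin--Selberg convolutions in the level aspect \cite{KMV} and in the weight aspect \cite{WW}. In degree two, congruences can do better: Jin \cite{Ji} recently proved by a $2$-adic argument that the central value is non-zero for every eigenform of level one with root number $+1$.

Triple product $L$-functions have degree eight, and much less is known about them. Their central values are governed by trilinear periods \cite{HK,GK,Ic}. For balanced weights the period lives on a definite quaternion algebra, which leads to exact formulas for first moments. In this way Feigon and Whitehouse \cite[Cor.~5.2]{FW} found, for a given newform of weight two and prime level $N>25$, at least a constant times $N^{3/4-\epsilon}$ non-zero values among the roughly $N^2$ triples of that weight and level containing it. Guan \cite{Gu} treated higher fixed weights. To our knowledge, the literature does not contain a positive proportion result for triple products of three varying newforms in either aspect.

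Triple product $p$-adic $L$-functions \cite{GS,Hs} are a second source of non-vanishing. However, finitely many Coleman families account for only boundedly many newforms of each weight. To reach almost all newforms of weight $k$ one needs about $k$ families at once, with slopes as large as a multiple of $k$. We therefore compare different families at the same weight, taking the slope as the variable.

\subsection{Density one non-vanishing}
\subsubsection{Set up}
Let $\theta$ be a character of $\BZ_3^\times$ of conductor $3^M$ with $M\geq2$, and let $k\geq2$ be even.

\begin{defn}
Let $\CF_k(\theta)$ be the set of cuspidal automorphic representations $\pi$ of $\PGL_2$ over $\BQ$, unramified at all primes other than $2$ and $3$, such that
\begin{itemize}
\item[i)] $\pi_\infty$ is the discrete series representation of weight $k$,
\item[ii)] $\pi_2$ is the twist of the Steinberg representation by an unramified character $\eta$,
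\item[iii)] $\pi_3$ is the principal series attached to a character of $\BQ_3^\times$ extending $\theta$.
\end{itemize}
Put $w(\pi)=\eta(2)\in\{\pm1\}$.
\end{defn}

Twisting identifies $\CF_k(\theta)$ with the set of newforms of weight $k$, level $2\cdot3^M$ and nebentypus $\theta^2$. It has $(k-1)3^{M-2}$ elements, and $\CF_k(\theta)=\CF_k(\theta^{-1})$.

A triple $\bk=(k_1,k_2,k_3)$ of even weights is \emph{balanced} if each is less than the sum of the other two. For such $\bk$ and $\bpi=(\pi_1,\pi_2,\pi_3)\in\prod_r\CF_{k_r}(\theta_r)$, write $L(s,\bpi)=L(s,\pi_1\times\pi_2\times\pi_3)$, with centre $s=1/2$. By \cite{Pr}, the local root numbers are $-1$ at infinity, $-w(\pi_1)w(\pi_2)w(\pi_3)$ at $2$, and $+1$ elsewhere. Hence
\begin{equation}\label{eq:sign}
\varepsilon(\bpi)=w(\pi_1)w(\pi_2)w(\pi_3).
\end{equation}
Let $\CF^+_\bk(\bth)$ be the set of triples with $\varepsilon(\bpi)=+1$. It contains asymptotically half of all triples (cf.~Proposition~\ref{prop:sheets}).

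\subsubsection{Main results}
Our first theorem involves no average over the weight.

\begin{thm}\label{thm:A}
Let $\theta$ have conductor $3^M$ with $M\geq8$. Put $\bth=(\theta,\theta,\theta)$ and $\bk=(k,k,k)$. As $k\to\infty$ through even integers,
\[
\frac{\#\{\bpi\in\CF^+_\bk(\bth)\mid L(1/2,\bpi)\neq0\}}{\#\CF^+_\bk(\bth)}\longrightarrow1.
\]
\end{thm}

The second allows different weights and different characters.

\begin{defn}
A triple $\bth=(\theta_1,\theta_2,\theta_3)$ of characters of the same conductor $3^M$ is generic if $M\geq 8$ and each of the four characters $\theta_1\theta_2^{\pm1}\theta_3^{\pm1}$ has conductor exponent at least $3M/4+1$.
\end{defn}

For example, $(\theta,\theta,\theta)$ is generic for $M\geq8$. The proportion of generic triples tends to $1$ as $M\to\infty$.

\begin{thm}\label{thm:B}
Let $\bth$ be generic, and let $\CF^+(X)$ be the union of the sets $\CF^+_\bk(\bth)$ over all balanced $\bk$ with $k_1,k_2,k_3\leq X$. As $X\to\infty$,
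\[
\frac{\#\{\bpi\in\CF^+(X)\mid L(1/2,\bpi)\neq0\}}{\#\CF^+(X)}\longrightarrow1.
\]
\end{thm}

\begin{remark}\noindent
\begin{itemize}
\item[i)] The family in Theorem~\ref{thm:A} has about $k^3$ members, of analytic conductor about $k^8$. The proof uses no moment of $L$-functions, and it gives no rate of convergence.
\item[ii)] We do not treat other levels, nor central derivatives in the case of root number $-1$.
\end{itemize}
\end{remark}

\subsection{Idea of the proof}
We transfer the newforms to the Hamilton quaternions over $\BQ$. Near the boundary of weight space, the corresponding $3$-adic eigencurve is a disjoint union of annuli indexed by $n\geq0$, which we call sheets. This follows from the work of Liu, Wan and Xiao \cite{LWX}; slopes in this example were first computed by Jacobs \cite{Ja}. The members of $\CF_k(\theta)$ lie on the first $\#\CF_k(\theta)$ sheets, one on each. The argument then has three steps.
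\begin{itemize}
\item \emph{Analyticity in the slope.} An eigenform of slope between $i$ and $i+1$ takes values in the dual of a space of polynomials, and is concentrated near the coefficient of $x^i$. We show that its expansion around this coefficient is locally analytic in $i$ and the weight. The starting point is the approximation of $U_p$ by blocks of weight two, due to Wan, Xiao and Zhang \cite{WXZ}.
\item \emph{Recurrences.} As test vectors we use $p$-adic microlocal lifts \cite{Ne} in a position that is stable in the sense of Nelson and Venkatesh \cite{NV}. The period, as a function of the three slopes and weights, then lies in a finitely generated module over a Noetherian ring of analytic functions, and shifts of the slopes act on this module. So a zero set of positive density contains a whole residue class of slopes. This adapts an argument for recurrence sequences and return sets due to B\'ezivin \cite{Be}, Methfessel \cite{Me} and Bell--Ghioca--Tucker \cite{BGT}.
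\item \emph{Passage between sheets.} The residue class reaches down to bounded slopes, and so the $3$-adic period vanishes on a residue class of triples of sheets. We move along the sheets to conductor $9$ and switch refinements there, as in the ping pong of Newton and Thorne \cite{NT}. In conductor $9$ the class number is one, and linear algebra gives a contradiction.
\end{itemize}

\subsection{Vistas}
The level is used in two ways: the sheets have degree one over weight space, and switching refinements links any two of them with the same sign at $2$. For a general level one would need to know that the triple product $p$-adic $L$-function is non-zero on every triple of components allowed by the local signs. The restriction $M\geq8$ serves to make the expansion in \S\ref{s:rec} converge.

\subsection{Contents}
Section~\ref{s:bck} fixes conventions for quaternionic forms, and section~\ref{s:sheets} describes the sheets. Section~\ref{s:period} constructs the $3$-adic period and proves that it does not vanish identically on a residue class of sheets. Sections~\ref{s:slope} and~\ref{s:rec} establish the analyticity in the slope and the recurrences. The theorems are proved in section~\ref{s:proof}.

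\section{Background}\label{s:bck}
\subsection{Notation}
Fix an isomorphism $\ov\BQ_3\cong\BC$. Let $v$ be the $3$-adic valuation with $v(3)=1$, let $|\cdot|=3^{-v(\cdot)}$, and let $|\cdot|_\infty$ be the complex absolute value. For $x\in\BZ_3^\times$ write $x=\omega(x)\langle x\rangle$ with $\omega(x)=\pm1$ and $\langle x\rangle\in1+3\BZ_3$. Put $\BN=\BZ_{\geq0}$. Bold letters denote triples, indexed by $r$ modulo $3$. We write weights as $k=2l+2$. Thus $\bk$ is balanced if and only if $l_r\leq l_{r-1}+l_{r+1}$ for all $r$, and then we also call $\bl$ balanced.

\subsection{The Hurwitz order}
Let $B$ be the quaternion algebra over $\BQ$ ramified at $2$ and $\infty$, and $\CO$ the Hurwitz order. Identify $\CO\otimes\BZ_3$ with $\mathrm M_2(\BZ_3)$. Put $G=\PGL_2(\BQ_3)$ and $K=\PGL_2(\BZ_3)$, and let $\Gamma\subset G$ be the image of $\CO[1/3]^\times$. Since $\CO$ has class number one, $G=\Gamma K$. The group $\Gamma\cap K=\CO^\times/\{\pm1\}$ has order $12$. Let $\varpi\in K$ be the image of an element of $\CO$ of reduced norm $2$. It normalizes $\Gamma$, and $\varpi^2\in\Gamma$ while $\varpi\notin\Gamma$.

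For $M\geq2$ put $h=3^{M-2}$, $m=\lceil M/2\rceil$ and $m'=\lfloor M/2\rfloor$. Let $J\subset K$ be the group of classes of matrices
\[
j=\mat abcd,\qquad a,d\in\BZ_3^\times,\quad b\in3^{m'}\BZ_3,\quad c\in3^m\BZ_3,
\]
and put $t(j)=\det(j)/d^2$. Modulo $3^M$, the map $t$ is the homomorphism $j\mapsto a/d$.

\begin{lem}\label{lem:free}
The group $\Gamma$ acts freely on $G/J$, with $h$ orbits.
\end{lem}
\begin{proof}
The group $J$ is conjugate in $G$ to the stabilizer in $K$ of a point of $\BP^1(\BZ/3^M\BZ)$, a set with $12h$ elements. A non-trivial element of $\Gamma\cap K$ is represented by a root of $X^2+1$ or $X^2+X+1$. These polynomials have no root modulo $9$, so it has no fixed point on this set.
\end{proof}

\subsection{Principal series}
Elements of $\BQ_3^2$ are row vectors, and $u\wedge u'$ denotes the determinant. For a continuous character $\delta:\BQ_3^\times\to\ov\BQ_3^\times$, let $I(\delta)$ be the space of locally analytic functions $F$ on $\BQ_3^2\setminus\{0\}$ with $F(au)=\delta(a)^2F(u)$. The group $G$ acts by
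\[
(gF)(u)=\delta(\det g)^{-1}F(ug).
\]
We regard $F$ as a section of a line bundle on $\BP^1(\BQ_3)$, and write $F(x)$ for $F((x,1))$. For smooth $\vartheta$, let $I^\infty(\vartheta)\subset I(\vartheta)$ be the subspace of locally constant functions. Let $V_l\subset I(x^l)$ be the space of homogeneous polynomials of degree $2l$. Multiplication embeds $I^\infty(\vartheta)\otimes V_l$ in $I(x^l\vartheta)$. Endomorphisms of $V_l$ act on the dual $V_l^*$ from the right, by composition.

Let $\pi\in\CF_{2l+2}(\theta)$. There is a unique extension $\vartheta$ of $\theta$ such that $\pi_3\cong I^\infty(\vartheta)$. We have
\begin{equation}\label{eq:twin}
|\vartheta(3)|_\infty=3^{1/2},\qquad I^\infty(\vartheta)\cong I^\infty(\vartheta^{-1}|\cdot|^{-1}),
\end{equation}
the first because $\pi_3$ is tempered.

\subsection{Quaternionic forms}
Let $\vartheta$ be any smooth extension of $\theta$. By the Jacquet--Langlands correspondence and multiplicity one, the $\Gamma$-invariant linear forms on $I^\infty(\vartheta)\otimes V_l$ have a basis $\mu_\pi$ indexed by the $\pi\in\CF_{2l+2}(\theta)$ with $\pi_3\cong I^\infty(\vartheta)$. Moreover,
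\begin{equation}\label{eq:AL}
\mu_\pi\circ\varpi=w(\pi)\mu_\pi .
\end{equation}

Let $\xi\in I^\infty(\vartheta)$ be the section supported on the ball $x\in3^m\BZ_3$ with $\xi(x)=1$ there. Then $j\xi=\theta(t(j))^{-1}\xi$ for $j\in J$. By the theory of new vectors \cite{Ca}, the $I^\infty(\vartheta)$ are the only irreducible smooth representations of $G$ having such an eigenvector, and it is unique up to a scalar. Hence the functions
\[
\phi_\pi(g)(P)=\mu_\pi(g(\xi P))\qquad(g\in G,\ P\in V_l)
\]
for $\pi\in\CF_{2l+2}(\theta)$ form a basis of
\[
S_l(\theta)=\{\phi:\Gamma\backslash G\to V_l^*\mid\phi(gj)=\theta(t(j))^{-1}\phi(g)j\ \text{ for }j\in J\}.
\]
By Lemma~\ref{lem:free}, this space has dimension $(2l+1)h$.

\subsection{Trilinear forms}
For balanced $\bl$, the polynomial
\[
\Delta_\bl=\prod_r(u_r\wedge u_{r+1})^{l_r+l_{r+1}-l_{r-1}}\in V_{l_1}\otimes V_{l_2}\otimes V_{l_3}
\]
is $G$-invariant. For $\bpi\in\prod_r\CF_{2l_r+2}(\theta_r)$ and $F\in\bigotimes_rI^\infty(\vartheta_r)$, put
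\[
\CI_\bpi(F)=\int_{\Gamma\backslash G}(\mu_{\pi_1}\otimes\mu_{\pi_2}\otimes\mu_{\pi_3})(gF\cdot\Delta_\bl)\,dg,
\]
where $K$ has volume one. We call $\bpi$ \emph{distinguished} if $\CI_\bpi\neq0$. The form $\CI_\bpi$ is a restriction of the automorphic trilinear period on $B^\times/\BQ^\times$. So this notion depends only on $\bpi$, and it is unaffected by replacing $\theta_r$ with $\theta_r^{-1}$. By the theorem of Harris--Kudla \cite{HK} and Ichino \cite[Thm.~1.1]{Ic}, the trilinear period can be non-zero only if the central value is. Thus
\begin{equation}\label{eq:HK}
\bpi\text{ is distinguished}\ \Longrightarrow\ L(1/2,\bpi)\neq0.
\end{equation}

\subsection{Conductor nine}
For $M=2$ we have $h=1$, and distinguished triples can be found by hand.

\begin{lem}\label{lem:nine}\noindent
\begin{itemize}
\item[i)] Let $\theta$ have conductor $9$. Exactly $l+1$ of the $2l+1$ members of $\CF_{2l+2}(\theta)$ satisfy $w(\pi)=(-1)^l\theta(-1)$.
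\item[ii)] Let $\theta_1,\theta_2,\theta_3$ have conductor $9$ and trivial product, and let $l\geq2$. For any signs with $w_1w_2w_3=1$, there is a distinguished $\bpi\in\prod_r\CF_{2l+2}(\theta_r)$ with $w(\pi_r)=w_r$.
\end{itemize}
\end{lem}
\begin{proof}
Evaluation at $1$ identifies $S_l(\theta)$ with $V_l^*$. Write $\varpi=\gamma j_0$ with $\gamma\in\Gamma$ and $j_0\in J$. Then $j_0\neq1$ and $j_0^2\in\Gamma\cap J=\{1\}$. So $j_0$ has trace zero, and $t(j_0)\equiv-1\bmod9$. By \eqref{eq:AL},
\[
\phi_\pi(1)j_0=\theta(-1)w(\pi)\phi_\pi(1).
\]
Thus the $\phi_\pi(1)$ with $w(\pi)=w$ form a basis of the $\theta(-1)w$-eigenspace of $j_0$. Over $\ov\BQ_3$ we may conjugate $j_0$ to $\diag(-1,1)$, which acts on $x^i\in V_l$ by $(-1)^{i-l}$. Part i) follows.

In part ii) the vector $\xi_1\otimes\xi_2\otimes\xi_3$ is $J$-invariant, so the value of $\CI_\bpi$ on it is a non-zero multiple of $\langle\bigotimes_r\phi_{\pi_r}(1),\Delta_\bl\rangle$. It suffices to show that
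\[
\Delta_\bl=\big((x_1-x_2)(x_2-x_3)(x_3-x_1)\big)^l
\]
has a non-zero component in each tensor product of eigenspaces whose eigenvalues have product $1$. The coefficients of $x_1^{2l}$ and $x_1^{2l-1}$ are $\pm(x_2-x_3)^l$ and $\pm l(x_2+x_3)(x_2-x_3)^l$. For $l\geq2$, neither is an even or an odd function of $x_2$. Hence all four pairs of eigenvalues occur on the first two factors. The third eigenvalue is determined by the invariance of $\Delta_\bl$.
\end{proof}

\section{The sheets of the eigencurve}\label{s:sheets}
This section places the members of $\CF_k(\theta)$ in analytic families.

For a continuous character $\kappa$ of $\BZ_3^\times$, put $T_\kappa=\kappa(\exp3)-1$. Let $\CH=\CH_+\sqcup\CH_-$ be the part of weight space where $0<v(T_\kappa)<1$, with $\kappa(-1)=\pm1$ on the annulus $\CH_\pm$. If $\theta$ has conductor $3^M$, then $v(T_{x^l\theta})=1/2h$. Write $I(\kappa,\lambda)=I(\delta)$ for the extension $\delta$ of $\kappa$ with $\delta(3)=\lambda$.

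\subsection{Slopes}
For $\chi\in\CH_+$, let $S^\dagger(\chi)$ be the space of overconvergent automorphic forms on $B^\times$ of weight $\chi$ and tame level $\prod_{\ell\neq3}\CO_\ell^\times$, with its compact operator $U_3$ (cf.~\cite{Bu1,Bu2}). We use the following.

\begin{fact}\label{fact}\noindent
\begin{itemize}
\item[i)] {\rm(\cite[Thm.~1.3]{LWX})} Over $\CH_+$, the spectral curve of $U_3$ is a disjoint union of possibly empty spaces $X_I$, finite and flat over $\CH_+$, where $I$ runs over the sets $\{n\}$ and $(n,n+1)$ for $n\in\BN$. The slope at a point of $X_I$ of weight $\chi$ lies in $2v(T_\chi)\cdot I$.
\item[ii)] {\rm(\cite[Prop.~4]{Bu1})} In weight $x^a\psi$, with $a\in\BN$ and $\psi$ of finite order, the forms of slope less than $a+1$ are classical.
\item[iii)] {\rm(Atkin--Lehner theory, cf.~\cite[\S3]{LWX})} For $\psi$ of conductor $9$, the map $s\mapsto a+1-s$ takes the slopes of the classical forms of level $9$ and weight $x^a\psi$ to those of weight $x^a\psi^{-1}$, with multiplicities.
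\end{itemize}
\end{fact}

\begin{lem}\label{lem:deg}
Each $X_{(n,n+1)}$ has degree one over $\CH_+$, and each $X_{\{n\}}$ is empty.
\end{lem}
\begin{proof}
Take $\chi=x^a\psi\in\CH_+$ with $\psi$ of conductor $9$. Then $2v(T_\chi)=1$, and the classical space has dimension $a+1$ by Lemma~\ref{lem:free}. Since $\psi$ and $\psi^{-1}$ are conjugate over $\BQ_3$, the classical slopes are symmetric under $s\mapsto a+1-s$.

For $a=0$ the only classical slope is therefore $1/2$. So $X_{\{0\}}$ is empty and $X_{(0,1)}$ has degree one. For any $a$, the symmetry now shows that exactly one slope lies in $(a,a+1)$. The intervals $(0,1),\dots,(a,a+1)$ then account for all the classical slopes, so no slope equals $a$.
\end{proof}

\subsection{Families of invariant functionals}
\begin{prop}\label{prop:sheets}
There are analytic functions $\lambda_n$ on $\CH$, for $n\in\BN$, with the following properties.
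\begin{itemize}
\item[1)] Up to a scalar, $I(\kappa,\lambda_n(\kappa))$ has a unique non-zero continuous $\Gamma$-invariant functional $\mu_{n,\kappa}$. Over any closed subannulus of $\CH$, it can be chosen to depend analytically on $\kappa$.
\item[2)] Let $\kappa=x^l\theta$ with $\theta$ of conductor $3^M$. Then $v(\lambda_n(\kappa))=(2n+1)/2h$. There is an enumeration
\[
\CF_{2l+2}(\theta)=\{\pi_n(l,\theta)\mid0\leq n<(2l+1)h\}
\]
such that, for $\pi=\pi_n(l,\theta)$, we have $3^l\vartheta(3)=\lambda_n(\kappa)$ and $\mu_{n,\kappa}$ restricts to a non-zero multiple of $\mu_\pi$.
\item[3)] We have $\pi_n(l,\theta)=\pi_{(2l+1)h-1-n}(l,\theta^{-1})$.
\item[4)] We have $w(\pi_n(l,\theta))=(-1)^{n+l}\theta(-1)$.
\end{itemize}
\end{prop}
\begin{proof}
1) Let $\CA_\kappa\subset I(\kappa,\lambda)$ consist of the sections supported on the ball $x\in\BZ_3$. It is a representation of an Iwahori subgroup $\mathrm{Iw}$, independent of $\lambda$. The natural map $\mathrm{ind}_{\mathrm{Iw}}^G\CA_\kappa\to I(\kappa,\lambda)$ from the compact induction is surjective. Cutting a ball into its three maximal subballs gives the relation $U_3=\lambda$. These relations generate the kernel, since repeated cutting turns any finite collection of balls into fibres of a single map $\BP^1(\BQ_3)\to\BP^1(\BZ/3^N\BZ)$.

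The $\Gamma$-coinvariants of the induction are $S^\dagger(\kappa^2)$, twisted by the character $g\mapsto\kappa(\det g\cdot|\det g|)^{-1}$. This character is trivial on $\CO[1/3]^\times$ and on $\diag(3,1)$, so the twist does not change the eigenvalues of $U_3$. Hence the invariant functionals on $I(\kappa,\lambda)$ are the $\lambda$-eigenvectors in the dual of $S^\dagger(\kappa^2)$. Let $\lambda_n(\kappa)$ be the eigenvalue given by $X_{(n,n+1)}$ in weight $\kappa^2$. It is simple by Lemma~\ref{lem:deg}. By Riesz theory \cite{Bu2} the eigenlines form a line bundle, which is free over a closed annulus.

2) The number $\lambda_n(\kappa)$ has valuation in $(n/h,(n+1)/h)$. It lies in $\BQ_3(\theta)$, whose value group is $\frac1{2h}\BZ$. This gives its valuation. For $n<(2l+1)h$ the slope is less than $2l+1$. So $\mu_{n,\kappa}$ is non-zero on $I^\infty(\vartheta)\otimes V_l$ by Fact~\ref{fact}~ii), where $\vartheta(3)=3^{-l}\lambda_n(\kappa)$. We obtain $(2l+1)h$ members of $\CF_{2l+2}(\theta)$ with distinct components at $3$, and these are all of its members.

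3) By \eqref{eq:twin}, replacing $\theta$ with $\theta^{-1}$ replaces the eigenvalue $\lambda$ with $3^{2l+1}/\lambda$. Compare valuations.

4) The element $\varpi$ acts on $\mu_{n,\kappa}$ by a sign. This sign is analytic in $\kappa$, so it is a constant $w_{n,\epsilon}$ on $\CH_\epsilon$. For any $l$ there is a $\theta$ of conductor $9$ with $x^l\theta\in\CH_\epsilon$, and 3) gives $w_{n,\epsilon}=w_{2l-n,\epsilon}$ for $n\leq2l$. So $w_{n,\epsilon}$ depends only on the parity of $n$. There are $l+1$ even and $l$ odd integers $n\leq2l$, and Lemma~\ref{lem:nine}~i) yields $w_{n,\epsilon}=(-1)^n\epsilon$.
\end{proof}

\section{The $3$-adic trilinear period}\label{s:period}
We attach an analytic function to each triple of sheets and show that it cannot vanish on too many of them (see Proposition~\ref{prop:pingpong}). It is a version of the balanced $p$-adic $L$-function of \cite{GS,Hs}. Only its zeros matter for us, and so a short construction suffices.

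\subsection{Construction}
Let $\CT\subset\BP^1(\BQ_3)^3$ be the set of triples of distinct points, on which $G$ acts simply transitively. The triples that are distinct modulo $3$ form a single $K$-orbit $\CT_0$. For characters $\delta_1,\delta_2,\delta_3$, the function
\[
\CK(u_1,u_2,u_3)=\prod_r(\delta_r\delta_{r+1}\delta_{r-1}^{-1})(u_r\wedge u_{r+1})
\]
is a $G$-invariant section over $\CT$ of the external product of the three line bundles.

\begin{defn}
For $\bn\in\BN^3$ and $\bka\in\CH^3$, let $\delta_r$ correspond to $(\kappa_r,\lambda_{n_r}(\kappa_r))$ and put
\[
\CP_\bn(\bka)=(\mu_{n_1,\kappa_1}\otimes\mu_{n_2,\kappa_2}\otimes\mu_{n_3,\kappa_3})(1_{\CT_0}\CK).
\]
\end{defn}

For primitive vectors representing a point of $\CT_0$, the $u_r\wedge u_{r+1}$ are units. So $1_{\CT_0}\CK$ is analytic in $\bka$, and $\CP_\bn$ is a section of a line bundle on $\CH^3$.

\subsection{Interpolation}
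Let $\bl$ be balanced, $\kappa_r=x^{l_r}\theta_r$ and $\pi_r=\pi_{n_r}(l_r,\theta_r)$. Then $\CK=\CK^\infty\Delta_\bl$, where $\CK^\infty$ is formed with the $\vartheta_r$ in place of the $\delta_r$. For $F\in\bigotimes_rI^\infty(\vartheta_r)$ supported in $\CT$, let $\Lambda(F)$ be the integral of the function $F/\CK^\infty$ over $\CT\cong G$.

\begin{prop}\label{prop:interp}
If $F$ is supported in $\CT$ and $\Lambda(F)\neq0$, then
\[
\CI_\bpi(F)\neq0\iff\CP_\bn(\bka)\neq0\iff\bpi\text{ is distinguished}.
\]
\end{prop}
\begin{proof}
Scale $\mu_{\pi_r}$ to be the restriction of $\mu_{n_r,\kappa_r}$, and let $\mu$ be their tensor product. We have $\sum_{\gamma\in\Gamma}\gamma1_{\CT_0}=12$ on $\CT$. For any $F$ supported in $\CT$, unfolding gives
\[
12\,\CI_\bpi(F)=\int_G\mu(1_{\CT_0}\cdot gF\cdot\Delta_\bl)\,dg=\Lambda(F)\,\CP_\bn(\bka),
\]
since $\int_GgF\,dg=\Lambda(F)\CK^\infty$. It remains to show that $\CP_\bn(\bka)=0$ implies $\CI_\bpi=0$.

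In that case $\CI_\bpi$ is an invariant functional on the smooth sections over the complement of $\CT$, which consists of four orbits. The sections over the diagonal form $I^\infty(\vartheta_1\vartheta_2\vartheta_3)$, which has an invariant functional only if $\vartheta_1\vartheta_2\vartheta_3=|\cdot|^{-1}$. Each other orbit has a split torus as stabilizer, and carries an invariant functional only if one of the characters $\vartheta_r\vartheta_{r+1}\vartheta_{r-1}^{-1}$ is trivial. Both are excluded by the absolute values in \eqref{eq:twin}.
\end{proof}

\subsection{Non-vanishing on residue classes of sheets}
For $\bep\in\{\pm1\}^3$, let $\CC_\bep\subset\prod_r\CH_{\epsilon_r}$ be the annulus on which $\kappa_1,\kappa_2,\kappa_3$ have the same restriction to $1+3\BZ_3$.

\begin{prop}\label{prop:pingpong}
Let $\bn^0\in\BN^3$ satisfy $\prod_r(-1)^{n_r^0}\epsilon_r=1$, and let $Q>0$ be even. There is an $\bn\in\BN^3$ with $\bn\equiv\bn^0\bmod Q$ such that $\CP_\bn$ is not identically zero on $\CC_\bep$.
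\end{prop}
\begin{proof}
Suppose not. Write $\epsilon_r=(-1)^{e_r}$, fix a cubic character $\theta_0$ of conductor $9$, and put
\[
\kappa_r^\pm(l)=\omega^{e_r}\langle x\rangle^l\theta_0^{\pm1}.
\]
This is an analytic map from the closed unit disc to a closed subannulus of $\CH_{\epsilon_r}$. For $l\in\BN$ its value is $x^l\cdot\omega^{e_r-l}\theta_0^{\pm1}$. We prove the following assertion by induction on $a\in\{0,1,2,3\}$.
\begin{itemize}
\item[$(*_a)$] Let $n_r\equiv n_r^0\bmod2$ for $r\leq a$, and $n_r\equiv n_r^0\bmod Q$ for $r>a$. Then, for all $l$, the period $\CP_\bn$ vanishes at the point with coordinates $\kappa_r^-(l)$ for $r\leq a$ and $\kappa_r^+(l)$ for $r>a$.
\end{itemize}
Our hypothesis gives $(*_0)$. Assume $(*_{a-1})$, and let $\bn$ be as in $(*_a)$. There are infinitely many $l\in\BN$ with $2l\geq\max_r n_r$ and $2l-n_a\equiv n_a^0\bmod Q$. For these, Proposition~\ref{prop:sheets}~3) gives
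\[
\pi_{n_a}(l,\omega^{e_a-l}\theta_0^{-1})=\pi_{2l-n_a}(l,\omega^{e_a-l}\theta_0).
\]
So the triple of automorphic representations at the point in $(*_a)$ also occurs in $(*_{a-1})$. By Proposition~\ref{prop:interp} it is not distinguished, and $\CP_\bn$ vanishes at that point. An analytic function on the closed disc with infinitely many zeros is zero, which proves $(*_a)$.

Now take $l\geq2$ with $l\equiv e_1+e_2+e_3\bmod2$. The characters $\theta_r=\omega^{e_r-l}\theta_0^{-1}$ have trivial product. By $(*_3)$ and Proposition~\ref{prop:sheets}~4), no triple in $\prod_r\CF_{2l+2}(\theta_r)$ with signs $(-1)^{n_r^0}\epsilon_r$ is distinguished. This contradicts Lemma~\ref{lem:nine}~ii).
\end{proof}

\section{Variation of eigenforms with the slope}\label{s:slope}
In this section $\theta$ has conductor $3^M$ with $M\geq8$. Put $L=\BQ_3(\mu_{3^{M-1}})$ and $\rho=m'-2\geq2$. We interpolate the forms $\phi_\pi$ in the weight and the slope simultaneously (see Theorem~\ref{thm:slope}).

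\subsection{Set-up}
View $V_l$ as the polynomials in $x$ of degree at most $2l$, with the operators
\[
H=x\frac d{dx},\qquad E_+=\frac d{dx},\qquad E_-=2lx-x^2\frac d{dx}.
\]
Put $n(b)=\mat1b01$ and $\bar n(c)=\mat10c1$. Any $j\in J$ is a product $n(b)\diag(t,1)\bar n(c)$ with $b\in3^{m'}\BZ_3$, $c\in3^m\BZ_3$ and $t=t(j)$. It acts on $V_l$ by
\begin{equation}\label{eq:j}
j=\exp(bE_-)\,t^{H-l}\exp(cE_+).
\end{equation}
Let $f_i\in V_l^*$ be the coefficient of $x^i$, so that $f_i=0$ unless $0\leq i\leq2l$. For $i$ in this range,
\begin{equation}\label{eq:f}
f_iH=if_i,\qquad f_iE_+=(i+1)f_{i+1},\qquad f_iE_-=(2l-i+1)f_{i-1}.
\end{equation}
For $\nu\in\BZ$, write $E^\nu=E_+^\nu$ if $\nu\geq0$ and $E^\nu=E_-^{-\nu}$ otherwise.

We now make $i$ and $l$ variables. For an even $N$ and a class $\Omega=(i_0,l_0)+N\BZ^2$, let $R_\Omega$ be the Tate algebra over $L$ in $(i-i_0)/N$ and $(l-l_0)/N$. For $t\in\BZ_3^\times$, the function $t^{i-l}$ on $\Omega$ is a unit of the unit ball $R_\Omega^\circ$.

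\begin{defn}
Let $\CV_\Omega$ be the Banach $R_\Omega$-module with orthonormal basis $3^{\rho|\nu|}b_\nu$ for $\nu\in\BZ$. Put $p_\nu=(i+\nu+1)(2l-i-\nu)$, and define operators acting from the right by $b_\nu H=(i+\nu)b_\nu$ and
\begin{equation}\label{eq:b}
\begin{aligned}
b_\nu E_+&=b_{\nu+1},&b_{\nu+1}E_-&=p_\nu b_\nu&&(\nu\geq0),\\
b_\nu E_+&=p_\nu b_{\nu+1},&b_{\nu+1}E_-&=b_\nu&&(\nu<0).
\end{aligned}
\end{equation}
For $(i,l)\in\Omega$ with $0\leq i\leq2l$, the specialization $\CV_\Omega\to V_l^*$ evaluates the coefficients at $(i,l)$ and sends $b_\nu$ to $f_iE^\nu$.
\end{defn}

Here and below, $|\nu|$ is the ordinary absolute value of an index, and $V_l$ is taken over $L$. By \eqref{eq:f}, specialization is surjective and commutes with $H$ and $E_\pm$. We have $\|E_\pm\|\leq3^\rho$ on $\CV_\Omega$. Hence \eqref{eq:j} defines an operator $j$ on $\CV_\Omega$ compatible with specialization, and
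\begin{equation}\label{eq:japprox}
\|j-t(j)^{H-l}\|\leq3^{-2}.
\end{equation}

\begin{thm}\label{thm:slope}
Let $0\leq s<h$. There is an even $N$ with the following property. For each class $\Omega$ modulo $N$ there is a function $\Phi:G\to\CV_\Omega$ whose specialization at any $(i,l)\in\Omega$ with $0\leq i\leq2l$ is a non-zero multiple of $\phi_\pi$, where $\pi=\pi_{hi+s}(l,\theta)$.
\end{thm}

\subsection{The eigenvalue equation}
Put $\alpha=\diag(3,1)$ and $\alpha_y=\alpha\,\bar n(3^my)$ for $y\in\{0,1,2\}$. Let $\pi\in\CF_{2l+2}(\theta)$ and $\lambda=3^l\vartheta(3)$. The element $\alpha_y$ maps the part of $\xi P$ supported on $3^my+3^{m+1}\BZ_3$ to $\lambda^{-1}\xi\cdot P(3x+3^my)$. Therefore
\[
\lambda\,\phi_\pi(g)=\sum_y\phi_\pi(g\alpha_y^{-1})\,3^H\exp(3^myE_+).
\]
Let $\Sigma$ be a set of representatives for $\Gamma\backslash G/J$, and identify $S_l(\theta)$ with $(V_l^*)^\Sigma$. For $g\in\Sigma$, define $g_y\in\Sigma$ and $j_{g,y}\in J$ by $g\alpha_y^{-1}\in\Gamma g_yj_{g,y}$, and put $t_{g,y}=t(j_{g,y})$. Then the $\phi_\pi$ form an eigenbasis for the operator
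\[
(\phi U)(g)=\sum_y\theta(t_{g,y})^{-1}\phi(g_y)\,j_{g,y}\,3^H\exp(3^myE_+),
\]
with eigenvalues $\lambda_n(x^l\theta)$ for $n<(2l+1)h$.

Let $\Omega$ be a class modulo $2$, so that $R_\Omega=L\langle i,l\rangle$. The operator $3^{H-i}$ is unbounded on $\CV_\Omega$. Write it as $\Theta_+\Theta_-^{-1}$, where $b_\nu\Theta_\pm=3^{\max(\pm\nu,0)}b_\nu$. By \eqref{eq:b}, the operator $\tilde E=\Theta_-^{-1}E_+\Theta_-$ still has norm at most $3^\rho$. For $|z|\leq1$, define a bounded operator $\cD=\cD(z)$ on $\CV_\Omega^\Sigma$ by
\[
(\Phi\cD)(g)=\sum_y\theta(t_{g,y})^{-1}\Phi(g_y)\,j_{g,y}\,\Theta_+\exp(3^my\tilde E)-z\,\Phi(g)\Theta_-.
\]
It specializes to $(3^{-i}U-z)\Theta_-$. Decompose $\CV_\Omega^\Sigma$ according to $\nu$. By \eqref{eq:japprox}, the operator $\cD$ differs by an operator of norm at most $3^{-2}$ from the block diagonal operator with blocks
\begin{equation}\label{eq:blocks}
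3^{\max(\nu,0)}A_\nu-3^{\max(-\nu,0)}z.
\end{equation}
Here $A_\nu$ is the $h\times h$ matrix over $R_\Omega^\circ$ given by
\[
(\varphi A_\nu)(g)=\sum_y\chi_\nu(t_{g,y})\varphi(g_y),\qquad\chi_\nu(t)=\theta(t)^{-1}t^{i-l+\nu}.
\]
The next estimate is a variant of one in \cite{WXZ}.

\begin{lem}\label{lem:inv}
The matrix $A_\nu$ is invertible over $R_\Omega$, and $\|A_\nu^{-1}\|\leq3$.
\end{lem}
\begin{proof}
Modulo $9$, the character $\chi_\nu$ agrees with $\theta^{-1}$ on $1+9\BZ_3$. So $\chi_\nu\circ t$ is a character of $J$ with values in $(R_\Omega^\circ/9)^\times$. Consider the free module of functions $\varphi:\Gamma\backslash G\to R_\Omega^\circ/9$ with $\varphi(gj)=\chi_\nu(t(j))\varphi(g)$. The double cosets of $\alpha^{-1}$ and $\alpha$ act on it by
\[
\varphi\mapsto\sum_y\varphi(\,\cdot\,\alpha_y^{-1}),\qquad\varphi\mapsto\sum_{y'=0}^2\varphi(\,\cdot\,n(3^{m'}y')\alpha),
\]
and the first operator has matrix $A_\nu\bmod9$. Applying the first and then the second gives $\sum_{y,y'}\varphi(\,\cdot\,n(b)\bar n(c))$, with $b=3^{m'}y'$ and $c=-3^{m-1}y$. We have
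\[
n(b)\bar n(c)=\bar n(c)\mat{1+bc}{b}{-bc^2}{1-bc}.
\]
The last matrix lies in $J$, and $\chi_\nu\circ t$ takes the value $\theta(1+3^{M-1}yy')^2$ on it. The sum of these values over $y'$ is $3$ if $y=0$, and $0$ otherwise. Thus $A_\nu A'\equiv3\bmod9$ for a matrix $A'$ over $R_\Omega^\circ$. So $A_\nu A'/3$ is invertible over $R_\Omega^\circ$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:slope}}
Let $\CZ$ be the closed annulus $1/2h\leq v(z)\leq1-1/2h$. We work over the ring of analytic functions of $(i,l,z)$ on the product of the unit polydisc with $\CZ$.

\emph{Reduction to a finite matrix.} For $\nu\geq1$ the block \eqref{eq:blocks} is $-z(1-3^\nu z^{-1}A_\nu)$, and for $\nu\leq-1$ it is $A_\nu(1-3^{-\nu}zA_\nu^{-1})$. In both cases it has an inverse of norm at most $3$, by Lemma~\ref{lem:inv}. Write $\cD=\mat{\cD_{00}}{\cD_{01}}{\cD_{10}}{\cD_{11}}$, where the index $0$ refers to $\nu=0$ and the index $1$ to $\nu\neq0$. Since the error term has norm at most $3^{-2}$, the operator $\cD_{11}$ has an inverse of norm at most $3$. The $h\times h$ matrix
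\[
\Xi=\cD_{00}-\cD_{01}\cD_{11}^{-1}\cD_{10}
\]
therefore satisfies $\|\Xi-(A_0-z)\|\leq3^{-2}$.

Specialize at $(i,l)\in\Omega$ with $0\leq i\leq2l$. Then $\cD_{11}$ induces a surjective, hence invertible, endomorphism of a finite-dimensional space. So $\det\Xi(i,l,z)$ and $\det(3^{-i}U-z)$ have the same zeros in $\CZ$, with multiplicities. By Proposition~\ref{prop:sheets}~2), exactly one of them lies on the circle $v(z)=(2s+1)/2h$, namely $3^{-i}\lambda_{hi+s}(x^l\theta)$.

\emph{Passage to the limit.} Now let $(i,l)\in\BZ_3^2$ be arbitrary. On the circle $v(z)=1/2h$, the polynomial $\det(A_0-z)$ has Gauss norm at least $|z|^h=3^{-1/2}>3^{-2}$. Hence $\det\Xi(i,l,\cdot)$ is not identically zero on $\CZ$. Its number of zeros on the circle $v(z)=(2s+1)/2h$ is determined by the largest terms of its Laurent expansion, and so is locally constant in $(i,l)$. The integer points considered above are dense in $\BZ_3^2$. Thus there is always exactly one such zero. In particular it is simple and lies in $L$.

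By the implicit function theorem, on a small polydisc around any point of $\BZ_3^2$ this zero is an analytic function $z(i,l)$ with values in the circle. As it is simple, the adjugate of $\Xi(i,l,z(i,l))$ is non-zero. After shrinking the polydisc, some row $\Phi_0$ of the adjugate vanishes nowhere. Then $\Phi_0\Xi=0$, and
\[
\Phi=(\Phi_0,\,-\Phi_0\cD_{01}\cD_{11}^{-1})
\]
satisfies $\Phi\,\cD(z(i,l))=0$. Its specializations are non-zero eigenvectors of $U$ for the simple eigenvalue $\lambda_{hi+s}(x^l\theta)$. Extend $\Phi$ from $\Sigma$ to $G$ by $\Phi(\gamma gj)=\theta(t(j))^{-1}\Phi(g)j$. The compactness of $\BZ_3^2$ provides a single modulus $N$.\qed

\section{Recurrences for the periods}\label{s:rec}
Let $\bth$ be generic. We show that the periods, as functions of the slopes and weights, belong to a Noetherian module on which shifts act (see Proposition~\ref{prop:module}).

\subsection{Test vectors}\label{ss:test}
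Fix a character $\psi$ of $\BZ_3$ with kernel $3^M\BZ_3$. Since $2m\geq M$, there are $\tau_r\in\BZ_3^\times$ with $\theta_r(1+x)=\psi(\tau_rx)$ for $x\in3^m\BZ_3$. Replacing some $\theta_r$ by their inverses does not change the families. So we may and do assume that $\tau_1\equiv\tau_2\equiv\tau_3\bmod3$; no replacement is needed when the $\theta_r$ are equal. Then the numbers $\beta_r=\tau_{r-1}+\tau_{r+1}-\tau_r$ are units. Put $c_0=v(\tau_1+\tau_2+\tau_3)$. By genericity, $\theta_1\theta_2\theta_3$ has conductor exponent $M-c_0\geq3M/4+1$, whence
\begin{equation}\label{eq:c}
2c_0\leq\rho .
\end{equation}

Put $u_1^+=(1,0)$, $u_2^+=(0,1)$, $u_3^+=(-1,-1)$ and $u_r^-=\beta_{r-1}u_{r+1}^+-\beta_{r+1}u_{r-1}^+$. Then
\begin{equation}\label{eq:wedge}
\begin{gathered}
u_r^+\wedge u_{r+1}^+=1,\qquad u_r^+\wedge u_r^-=2\tau_r,\qquad u_r^-\wedge u_{r+1}^+=\beta_{r+1},\qquad u_r^+\wedge u_{r+1}^-=-\beta_r,\\
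u_r^-\wedge u_{r+1}^-=\beta_{r-1}(\tau_1+\tau_2+\tau_3).
\end{gathered}
\end{equation}
Let $\sigma_r\in\GL_2(\BZ_3)$ be the matrix with rows $u_r^-$ and $u_r^+$, and put $F_0=\bigotimes_r\sigma_r^{-1}\xi_r$.

\begin{lem}\label{lem:test}
The section $F_0$ is supported in $\CT$, and $\Lambda(F_0)\neq0$.
\end{lem}
\begin{proof}
The support is represented by the vectors $u_r=u_r^++x_ru_r^-$ with $x_r\in3^m\BZ_3$, on which $F_0$ is a non-zero constant. By \eqref{eq:wedge},
\[
u_r\wedge u_{r+1}\equiv1+\beta_{r+1}x_r-\beta_rx_{r+1}\bmod3^M.
\]
So $\CK^\infty(u_1,u_2,u_3)=\psi\big(\sum_r\beta_{r-1}(\beta_{r+1}x_r-\beta_rx_{r+1})\big)=\psi(0)=1$.
\end{proof}

\subsection{A finiteness lemma}
Let $\CX$ be the set of $(\bi,\bl)\in\BZ^6$ with $\bl$ balanced and $0\leq i_r\leq2l_r$. Put $\Delta'_\bl=(\sigma_1\otimes\sigma_2\otimes\sigma_3)\Delta_\bl$. For $\nu\in\BZ^3$, put $|\nu|=\sum_r|\nu_r|$ and define a function on $\CX$ by
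\[
C_\nu(\bi,\bl)=\big\langle f_{i_1}E^{\nu_1}\otimes f_{i_2}E^{\nu_2}\otimes f_{i_3}E^{\nu_3},\,\Delta'_\bl\big\rangle .
\]

\begin{lem}\label{lem:fin}
The function $3^{2c_0|\nu|}C_\nu$ is a $\BZ_3[\bi,\bl]$-linear combination of the $C_{\nu'}$ with $\nu'\in\{0,\pm1\}^3$.
\end{lem}
\begin{proof}
For $X\in\mathfrak{sl}_2(\BZ_3)$ put $q(u)=uX\wedge u$. Every binary quadratic form over $\BZ_3$ arises in this way. The tensor $\Delta'_\bl$ is killed by the sum over $r$ of the actions of $\sigma_rX\sigma_r^{-1}$ on the $r$-th factor. The lower left entry of this matrix is $q(u_r^+)/\det\sigma_r$, and the upper right entry is $-q(u_r^-)/\det\sigma_r$. Hence, for some $a_r\in\BZ_3$,
\begin{equation}\label{eq:rel}
\sum_r\Big(\frac{q(u_r^+)E_{r,+}-q(u_r^-)E_{r,-}}{\det\sigma_r}+a_r(H_r-l_r)\Big)\Delta'_\bl=0.
\end{equation}

Let $d=d(\nu)$ be the number of non-zero entries of $\nu$, and put $D(\nu)=2|\nu|-\binom d2\geq0$. We prove the stronger assertion with $3^{c_0D(\nu)}$ in place of $3^{2c_0|\nu|}$, by induction on $D(\nu)$. We may suppose that $|\nu_r|\geq2$ for some $r$. Let $u_0=u_r^{\mathrm{sgn}\,\nu_r}$, and let $\nu^0$ be obtained by moving $\nu_r$ one step towards $0$.

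Take for $q$ a product of two linear forms, one for each index $r'\neq r$. If $\nu_{r'}\neq0$, use $u\mapsto u\wedge u_{r'}^{\mathrm{sgn}\,\nu_{r'}}$. Otherwise use any integral form that is a unit at $u_0$. By \eqref{eq:wedge}, we have $v(q(u_0))\leq c_0(d-1)$.

Pair \eqref{eq:rel} with the functional defining $C_{\nu^0}$, and use \eqref{eq:b}. The terms that would increase a non-zero $|\nu_{r'}|$ with $r'\neq r$ have coefficient zero. So $q(u_0)C_\nu$ is a $\BZ_3[\bi,\bl]$-linear combination of functions $C_{\nu'}$ of three kinds:
\begin{itemize}
\item[a)] $|\nu'|=|\nu|$ and $d(\nu')=d+1$, so that $D(\nu')=D(\nu)-d$,
\item[b)] $\nu'=\nu^0$, so that $D(\nu')=D(\nu)-2$,
\item[c)] $|\nu'|=|\nu|-2$ and $d(\nu')\geq d-1$, so that $D(\nu')\leq D(\nu)-5+d$.
\end{itemize}
Since $1\leq d\leq3$, in each case $D(\nu')\leq D(\nu)-\max(d-1,1)$. This completes the induction.
\end{proof}

\subsection{The module of periods}
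Choose an even $N$ for which Theorem~\ref{thm:slope} holds for each $\theta_r$ and each $s$. Let $R$ be the ring of functions $\BZ^6\to L$ that are given on each class $(\bi^0,\bl^0)+N\BZ^6$ by an element of the Tate algebra in $(\bi-\bi^0)/N$ and $(\bl-\bl^0)/N$. It is a finite product of Tate algebras, hence Noetherian, and it is stable under translation. Let $\CN$ be the $R$-module of functions on $\CX$ generated by the $C_\nu$.

\begin{prop}\label{prop:module}\noindent
\begin{itemize}
\item[1)] The $R$-module $\CN$ is finitely generated.
\item[2)] For $P\in\CN$ and $\ba\in\BZ^3$, there is a $P^\ba\in\CN$ such that $P^\ba(\bi,\bl)$ is a non-zero multiple of $P(\bi+\ba,\bl)$ whenever both points lie in $\CX$.
\item[3)] For $\bs\in\{0,\dots,h-1\}^3$, there is a $P_\bs\in\CN$ such that $P_\bs(\bi,\bl)\neq0$ if and only if the triple $(\pi_{hi_r+s_r}(l_r,\theta_r))_r$ is distinguished.
\end{itemize}
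\end{prop}
\begin{proof}
Part 1) follows from Lemma~\ref{lem:fin}.

2) By \eqref{eq:f}, for $a\geq0$ we have
\[
f_iE^a=(i+1)\cdots(i+a)f_{i+a},\qquad f_iE^{-a}=(2l-i+1)\cdots(2l-i+a)f_{i-a}.
\]
So $\bigotimes_rf_{i_r}E^{a_r}=p(\bi,\bl)\bigotimes_rf_{i_r+a_r}$ for a polynomial $p$ without zeros on $\CX$. Then
\[
p(\bi,\bl)\,C_\nu(\bi+\ba,\bl)=\Big\langle\bigotimes_rf_{i_r}E^{a_r}E^{\nu_r},\Delta'_\bl\Big\rangle,
\]
which is a polynomial multiple of $C_{\ba+\nu}(\bi,\bl)$ by \eqref{eq:b}. As $R$ is stable under translation, the function $p(\bi,\bl)P(\bi+\ba,\bl)$ agrees with an element of $\CN$.

3) The section $F_0$ is fixed by the principal congruence subgroup $K'\subset K$ of level $3^M$. Since $G=\Gamma K$, the period $\CI_\bpi(F_0)$ is a non-zero multiple of
\[
\sum_g\Big\langle\bigotimes_r\phi_{\pi_r}(g\sigma_r^{-1}),\Delta'_\bl\Big\rangle,
\]
where $g$ runs over a fixed set of representatives for $K/K'$. On each class modulo $N$, replace $\phi_{\pi_r}$ by the specialization of the function in Theorem~\ref{thm:slope} for $(\theta_r,s_r)$. Call the result $P_\bs(\bi,\bl)$. It has the required zeros by Proposition~\ref{prop:interp} and Lemma~\ref{lem:test}.

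By the definition of $\CV_\Omega$, we have $P_\bs=\sum_\nu a_\nu C_\nu$ with $a_\nu\in R$ and $3^{-\rho|\nu|}a_\nu\to0$. Substitute the expressions for $C_\nu$ from Lemma~\ref{lem:fin}. In view of \eqref{eq:c}, the resulting coefficient of each $C_{\nu'}$ with $\nu'\in\{0,\pm1\}^3$ is a convergent series in $R$. Hence $P_\bs\in\CN$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{s:proof}
\subsection{Zero sets of positive density}
Let $\CU$ be an ultrafilter on the set of balanced $\bl$ along which $\min_rl_r\to\infty$. We say ``almost all $\bl$'' with reference to $\CU$. For $Z\subset\BZ^6$, let $Z_\bl$ be the set of $\bi$ with $(\bi,\bl)\in Z\cap\CX$, and put
\[
\dens(Z)=\lim_\CU\frac{\#Z_\bl}{\#\CX_\bl}.
\]
This density is finitely additive and invariant under translation of $\bi$.

\begin{prop}\label{prop:dens}
Suppose that $P\in\CN$ vanishes on a subset $Z\subset\CX$ of positive density. There are an even $Q$ and a class in $\BZ^3/Q\BZ^3$ such that, for almost all $\bl$, the class meets $Z_\bl$ and $P(\bi,\bl)=0$ for every $\bi\in\CX_\bl$ in the class.
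\end{prop}
\begin{proof}
For $Z'\subset\CX$, let $\CN(Z')$ be the submodule of functions vanishing on $Z'$. Since $\CN$ is Noetherian, we may shrink $Z$, keeping its density positive, so that $\CN(Z')=\CN(Z)$ for all $Z'\subset Z$ of positive density.

Let $\be_r$ be the standard basis vectors of $\BZ^3$. Two of the translates of $Z$ by multiples of $\be_r$ meet in a set of positive density. So there is a $Q_r\geq1$ such that $Z\cap(Z-\ba)$ has positive density for $\ba=\pm Q_r\be_r$. If $P'\in\CN(Z)$, then $P'^{\ba}$ vanishes on this intersection, and hence lies in $\CN(Z)$.

Let $Y\supset Z$ be the set of common zeros of $\CN(Z)$. We have shown that $Y_\bl$ is stable under the steps $\pm Q_r\be_r$ that stay in the box $\CX_\bl$. Put $Q=2Q_1Q_2Q_3$. Any two points of the box that are congruent modulo $Q$ are joined by such steps. So $Y_\bl$ contains the part in $\CX_\bl$ of each class modulo $Q$ that meets $Z_\bl$. Finally, $Z_\bl$ is non-empty for almost all $\bl$, and there are finitely many classes. One class therefore serves for almost all $\bl$.
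\end{proof}

\subsection{Conclusion}
Suppose that one of the two theorems is false. Normalize $\bth$ as in \S\ref{ss:test}. For $\eta>0$, let $W_\eta$ be the set of balanced $\bl$ for which at least $\eta\,\#\CX_\bl$ triples in $\CF^+_\bk(\bth)$ have $L(1/2,\bpi)=0$. We choose $\CU$ as follows.
\begin{itemize}
\item[A)] If Theorem~\ref{thm:A} fails, then some $W_\eta$ contains infinitely many weights $(l,l,l)$. Take a non-principal ultrafilter containing the set of these weights.
\item[B)] If Theorem~\ref{thm:B} fails, then some $W_\eta$ has positive upper density in $\BN^3$. Indeed, $\#\CF^+(X)\gg X^6$, while each weight contributes $O(X^3)$ triples. Take an ultrafilter containing $W_\eta$ and no set of density zero.
\end{itemize}
In both cases $\min_rl_r\to\infty$ along $\CU$, and the signs $\epsilon_r=(-1)^{l_r}\theta_r(-1)$ are constant for almost all $\bl$.

Index the triples by $\bn=h\bi+\bs$. For some $\bs$, the set $Z$ of $(\bi,\bl)$ for which the triple has root number $+1$ and central value zero has positive density. By \eqref{eq:HK}, the function $P_\bs$ vanishes on $Z$. Let $\bi^0+Q\BZ^3$ be the class given by Proposition~\ref{prop:dens}, with $\bi^0\in\BN^3$, and put $\bn^0=h\bi^0+\bs$. The class meets $Z_\bl$ and $Q$ is even. So \eqref{eq:sign} and Proposition~\ref{prop:sheets}~4) give $\prod_r(-1)^{n_r^0}\epsilon_r=1$.

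Fix any $\bn\in\BN^3$ with $\bn\equiv\bn^0\bmod hQ$. Then $\bn=h\bi+\bs$ with $\bi$ in the above class, and $\bi\in\CX_\bl$ for almost all $\bl$. By Propositions~\ref{prop:module}~3) and~\ref{prop:interp},
\begin{equation}\label{eq:zero}
\CP_\bn(x^{l_1}\theta_1,x^{l_2}\theta_2,x^{l_3}\theta_3)=0\qquad\text{for almost all }\bl.
\end{equation}

In case A), these are infinitely many points in a closed subannulus of $\CC_\bep$. So $\CP_\bn$ vanishes on $\CC_\bep$.

In case B), on a fixed parity class of $\bl$ the weight in \eqref{eq:zero} is given by an open immersion of the closed unit polydisc into $\prod_r\CH_{\epsilon_r}$. The zero set in $\BZ_3^3$ of a non-zero analytic function on the polydisc is closed and has Haar measure zero, so it meets $\BN^3$ in a set of density zero. Hence $\CP_\bn$ vanishes on the polydisc. It then vanishes on the irreducible space $\prod_r\CH_{\epsilon_r}$, which contains $\CC_\bep$.

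In either case, $\CP_\bn$ vanishes on $\CC_\bep$ for every $\bn\in\BN^3$ congruent to $\bn^0$ modulo $hQ$. This contradicts Proposition~\ref{prop:pingpong}, and both theorems follow.\qed

\end{document}
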